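\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\mi}{\mu_{\mathrm{in}}}
\newcommand{\mo}{\mu_{\mathrm{out}}}
\allowdisplaybreaks

\begin{document}

\title[Slowly rotating figures of equilibrium]{Slowly rotating figures of equilibrium are Maclaurin spheroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study global uniqueness for a homogeneous self-gravitating liquid which rotates rigidly with angular velocity~$\omega$. We prove that, if its mass~$M$ and its diameter~$D$ satisfy~$\omega^2D^3\le GM$, then the liquid fills a Maclaurin spheroid. No symmetry, connectedness, regularity or closeness to a ball is assumed, and the constant in this condition is optimal.

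Under the same condition, we show that every barotropic star is axially symmetric.

As an application, we prove that the Maclaurin spheroids are the only connected figures of equilibrium whose angular momentum lies below an explicit threshold.
\end{abstract}

\maketitle

\section{Introduction}

Let~$\Omega\subseteq\R^3$ be a non-empty, bounded open set, occupied by a liquid which rotates with angular velocity~$\omega\ge0$ about the~$x_3$-axis. We write~$x=(x',x_3)$ and choose units in which the density and the gravitational constant~$G$ equal one. The gravitational and the effective potential are
\begin{equation}\label{eq:potentials}
V(x)\coloneqq\int_\Omega\frac{dy}{|x-y|}\qquad\text{and}\qquad\psi(x)\coloneqq V(x)+\frac{\omega^2}{2}|x'|^2 .
\end{equation}
The set~$\Omega$ is a \textit{figure of equilibrium} if, for each connected component~$U$ of~$\Omega$, there is a constant~$C_U$ such that
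\begin{equation}\label{eq:main}
\begin{cases}
\psi=C_U&\text{on }\partial U,\\
\psi>C_U&\text{in }U.
\end{cases}
\end{equation}
The difference~$\psi-C_U$ is the pressure. Its positivity follows from the boundary condition when~$\omega^2<2\pi$, since~$\Delta\psi=2\omega^2-4\pi$ in~$\Omega$.

Problem~\eqref{eq:main} originates in Newton's work on the shape of the Earth. In 1742, Maclaurin showed that it is solved by the oblate spheroids, symmetric about the axis of rotation, whose eccentricity~$e$ satisfies
\begin{equation}\label{eq:maclaurin}
\frac{\omega^2}{\pi}=\frac{2\sqrt{1-e^2}\,(3-2e^2)}{e^3}\arcsin e-\frac{6(1-e^2)}{e^2}.
\end{equation}
These are the \textit{Maclaurin spheroids}, among which we count the balls for~$\omega=0$. Many other solutions were found later, such as Jacobi's triaxial ellipsoids, the figures of Poincar\'e~\cite{poincare} and Lyapunov bifurcating from the ellipsoids, rings, and double stars. We refer to the monographs of Chandrasekhar~\cite{chandra} and Lichtenstein~\cite{licht}.

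The converse question, whether a slowly rotating liquid \textit{must} be a Maclaurin spheroid, goes back to Legendre and Laplace, who treated it for nearly spherical bodies -- see~\cite{todhunter}. The perturbation theory of Lyapunov and Lichtenstein~\cite{licht} gives a rigorous answer in a small neighborhood of the ball. Without such a restriction, Lichtenstein proved that every figure has a horizontal plane of symmetry, and hence that only balls are in equilibrium for~$\omega=0$. A proof of the latter fact by moving planes, with no regularity assumptions, is in Fraenkel's book~\cite{fraenkel}. For~$\omega>0$, however, we are not aware of a global uniqueness theorem. Observe that the smallness of~$\omega$ alone cannot be enough, since~$\omega$ tends to zero along the Jacobi sequence.

The picture is similar for gaseous stars. Slowly rotating solutions were obtained near the spherical ones by Lichtenstein, Heilig~\cite{heilig}, Jang and Makino~\cite{jm}, and Strauss and Wu~\cite{sw}, while the variational solutions of Auchmuty and Beals~\cite{ab} are axially symmetric by construction. These results do not tell whether slow rotation forces axial symmetry.

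The closest global results known to us concern the planar analogue of~\eqref{eq:main}, which describes rotating vortex patches. Hmidi~\cite{hmidi}, by moving planes, and G\'omez-Serrano, Park, Shi and Yao~\cite{gpsy} proved radial symmetry when the angular velocity is negative, in which case the quadratic term has a favorable sign. For small positive angular velocity, Park~\cite{park} showed that a simply connected patch of given area is either a disc or reaches far from the center, with the optimal rate and a non-explicit constant. In our problem the quadratic term has the unfavorable sign. Moreover, the expected solution is not radial, so that its symmetries do not identify it.

We state our results in the next two subsections.

\subsection{Symmetry results.}

Our symmetry theorem does not require the density to be constant. By a \textit{rotating star} we mean a non-empty, bounded open set~$\Omega$, together with a bounded density~$\rho$ vanishing outside~$\Omega$, such that~\eqref{eq:main} holds with~$V\coloneqq\rho*|\cdot|^{-1}$ in~\eqref{eq:potentials} and
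\begin{equation}\label{eq:state}
\rho=f(\psi-C_U)\quad\text{in each component }U.
\end{equation}
Here,~$f:(0,+\infty)\to(0,+\infty)$ is an arbitrary non-decreasing function. Powers correspond to polytropic gases, and~$f\equiv1$ to figures of equilibrium. Throughout the paper, we set
\[
M\coloneqq\int_\Omega\rho\,dx\qquad\text{and}\qquad D\coloneqq\operatorname{diam}(\Omega),
\]
and we place the barycenter at the origin. As we recall in Section~\ref{sec:prelim}, this is not restrictive.

\begin{theorem}\label{th:symmetry}
Let~$(\Omega,\rho)$ be a rotating star such that
\begin{equation}\label{eq:kepler}
\omega^2D^3\le M.
\end{equation}
Then,~$\Omega$ is connected, and~$\rho$ depends only on~$|x'|$ and~$|x_3|$ and is non-increasing in both.
\end{theorem}

Equality in~\eqref{eq:kepler} is Kepler's third law for two point masses at distance~$D$. Thus,~\eqref{eq:kepler} asks that the diameter of the body does not exceed the radius of its synchronous orbit. The ratio~$\omega^2D^3/(GM)$ is about~$0.03$ for the Earth and~$0.7$ for Jupiter.

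\subsection{Uniqueness results.}

For a liquid, the same condition determines the shape completely. This is our main result.

\begin{theorem}\label{th:main}
Every figure of equilibrium satisfying~\eqref{eq:kepler} is a Maclaurin spheroid.
\end{theorem}

By~\eqref{eq:maclaurin}, the spheroids which occur are those with eccentricity up to approximately~$0.51$. The double stars of Lichtenstein~\cite{licht} show that neither theorem survives if the right-hand side of~\eqref{eq:kepler} is multiplied by a constant larger than one.

\begin{proposition}\label{prop:sharp}
For every~$\Lambda>1$, there is a figure of equilibrium with~$\omega^2D^3\le\Lambda M$ which is neither connected nor axially symmetric.
\end{proposition}

The proof of Theorem~\ref{th:symmetry} is based on the method of moving planes~\cite{serrin}. We compare the potential at two reflected points by bounding an odd kernel from below in terms of the diameter, as done by Ciraolo, Figalli, Maggi and Novaga~\cite[Proposition~3.1]{cfmn} and by Gatti, Scheuer and Weth~\cite[Lemma~4.1]{gsw}. In those papers the resulting first moment measures a defect of symmetry. Here it equals the mass times the distance of the plane from the axis, and so it can absorb the centrifugal term.

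Two more steps lead to Theorem~\ref{th:main}. In the variables~$(|x'|^2,x_3^2)$, the meridian of a spheroid is a segment. We first use oblique reflections to show that the meridian of~$\Omega$ has slope between~$-1$ and~$-1/2$ in these variables. Then, we enclose~$\partial\Omega$ between two homothetic spheroids, and we deduce from Newton's theorem on homoeoids that they coincide.

It is also classical to prescribe the mass and the angular momentum
\[
J\coloneqq\omega\int_\Omega|x'|^2\,dx,
\]
which are the conserved quantities. In this formulation, no information on the size of a connected figure is needed.

\begin{theorem}\label{th:momentum}
Let~$\Omega$ be a connected figure of equilibrium, and let~$a$ be the radius of a ball with the same volume. If
\[
J^2\le10^{-5}M^3a,
\]
then~$\Omega$ is a Maclaurin spheroid.
\end{theorem}

We do not determine the optimal constants within the class of connected figures. The Jacobi ellipsoids~\cite{chandra} show that they cannot exceed approximately~$3.85$ for the ratio~$\omega^2D^3/M$ and~$0.092$ for the ratio~$J^2/(M^3a)$.

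\subsection{Structure of the paper.}

Section~\ref{sec:prelim} recalls two integral identities and some facts about Newtonian potentials. We prove Theorem~\ref{th:symmetry} in Section~\ref{sec:symmetry} and Theorem~\ref{th:main} in Section~\ref{sec:uniqueness}. Theorem~\ref{th:momentum} is deduced in Section~\ref{sec:momentum}, and Section~\ref{sec:sharp} contains the proof of Proposition~\ref{prop:sharp}.

\section{Preliminaries}\label{sec:prelim}

All the material in this section is classical.

\subsection{Integral identities.}

Let~$(\Omega,\rho)$ be a rotating star. As~$\rho$ is bounded and compactly supported, we have~$\psi\in C^{1,\gamma}_{\rm loc}(\R^3)$ for all~$\gamma\in(0,1)$. Define the pressure by~$P\coloneqq\int_0^{\psi-C_U}f(\tau)\,d\tau$ in each component~$U$, and by~$P\coloneqq0$ outside~$\Omega$. By~\eqref{eq:main}, this function is Lipschitz and compactly supported, with~$\nabla P=\rho\nabla\psi$ almost everywhere. Since~$\int\rho\nabla V\,dx=0$ by antisymmetry, we get
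\[
\omega^2\int_\Omega\rho\,x'\,dx=0.
\]
Hence, after a translation, which is vertical if~$\omega>0$, we may and do assume that
\begin{equation}\label{eq:barycenter}
\int_\Omega\rho\,x\,dx=0.
\end{equation}

Suppose now that~$\Omega$ is a connected figure of equilibrium, and set~$W\coloneqq\int_\Omega V\,dx$ and~$I\coloneqq\int_\Omega|x'|^2\,dx$. From~$\int\operatorname{div}(Px)\,dx=0$ and~$\int_\Omega x\cdot\nabla V\,dx=-W/2$, we find that~$3\int P\,dx=W/2-\omega^2I$. On the other hand,~$\int P\,dx=W+\omega^2I/2-C_\Omega M$. Therefore,
\begin{equation}\label{eq:virial}
C_\Omega M=\frac56\left(W+\omega^2I\right).
\end{equation}

We also note that dilations map figures of equilibrium to figures of equilibrium with the same~$\omega$, and preserve the hypotheses of Theorems~\ref{th:main} and~\ref{th:momentum}.

\subsection{Newtonian potentials.}\label{subsec:potentials}

We write~$V_A(x)\coloneqq\int_A|x-y|^{-1}dy$ for a bounded measurable set~$A$. If~$A$ is a bounded domain of class~$C^{1,\gamma}$, with~$\gamma\in(0,1)$, then the second derivatives of~$V_A$ in~$A$ extend continuously to~$\overline A$. See, for instance, the Main Lemma in~\cite{mov}.

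For~$\kappa>0$, let~$E\coloneqq\{|x'|^2+x_3^2/\kappa<1\}$, so that~$|E|=4\pi\sqrt\kappa/3$. By~\cite[Chapter~3]{chandra},
\begin{equation}\label{eq:ellipsoid}
V_E(x)=\frac{3|E|}{4}\int_0^\infty\left(1-\frac{|x'|^2}{1+\tau}-\frac{x_3^2}{\kappa+\tau}\right)\frac{d\tau}{(1+\tau)\sqrt{\kappa+\tau}}\quad\text{for }x\in\overline E.
\end{equation}
In particular,~$V_E(0)-V_E$ agrees with a quadratic form on~$\overline E$. Since~$V_{tE}(x)=t^2V_E(x/t)$, we recover Newton's theorem, that is
\begin{equation}\label{eq:newton}
V_{E\setminus tE}=(1-t^2)\,V_E(0)\quad\text{on }t\overline E,\text{ for every }t\in(0,1).
\end{equation}

\section{Proof of the symmetry result}\label{sec:symmetry}

Let~$(\Omega,\rho)$ be a rotating star. Given~$\xi\in\Sph^2$ and~$\lambda\ge0$, we denote by
\[
x^\lambda\coloneqq x-2(x\cdot\xi-\lambda)\,\xi
\]
the reflection of~$x$ across the plane~$\{x\cdot\xi=\lambda\}$. For~$\phi\in C^1(\R^3)$, we set
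\[
\cD\phi(x,\lambda)\coloneqq-\int_0^1\partial_\xi\phi\big(x+\tau(x^\lambda-x)\big)\,d\tau .
\]
This function is continuous in~$(x,\lambda)$, it equals~$-\partial_\xi\phi(x)$ if~$x\cdot\xi=\lambda$, and
\[
\phi(x^\lambda)-\phi(x)=2(x\cdot\xi-\lambda)\,\cD\phi(x,\lambda).
\]
Since~$\partial\Omega$ may be rough, we will define the critical position through the sign of~$\cD\psi$ on the compact set
\[
\mathcal C\coloneqq\left\{(x,\lambda)\mid x\in\overline\Omega,\ 0\le\lambda\le x\cdot\xi\right\}.
\]
The first lemma transfers this information to~$\Omega$. As in~\cite[Lemma~3.1]{gsw}, we follow the reflection of a fixed point while the plane moves.

\begin{lemma}\label{lem:inclusion}
Let~$\lambda_0\ge0$, and assume that~$\cD\psi(x,\lambda)>0$ for all~$(x,\lambda)\in\mathcal C$ with~$\lambda>\lambda_0$. If~$x\in\Omega$ and~$\lambda_0\le\lambda<x\cdot\xi$, then the segment~$[x,x^\lambda]$ lies in~$\Omega$ and~$\rho(x^\lambda)\ge\rho(x)$.
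\end{lemma}

\begin{proof}
Let~$U$ be the component containing~$x$. The segment consists of the points~$x^\mu$ with~$\lambda\le\mu\le x\cdot\xi$. By assumption, and by continuity if~$\mu=\lambda_0$, they satisfy~$\psi(x^\mu)\ge\psi(x)>C_U$. Thus the segment does not meet~$\partial U$, and so it lies in~$U$. The inequality for~$\rho$ follows from~\eqref{eq:state}.
\end{proof}

The second lemma bounds the gravitational attraction from below.

\begin{lemma}\label{lem:kernel}
Let~$\lambda>0$, and assume that~$\rho(y^\lambda)\ge\rho(y)$ whenever~$y\cdot\xi>\lambda$. Then,
\[
d\nu(y)\coloneqq\frac{\big(\rho(y)-\rho(y^\lambda)\big)(\lambda-y\cdot\xi)_+}{\lambda M}\,dy
\]
is a probability measure concentrated on~$\Omega$, and for all~$x\in\overline\Omega$ with~$x\cdot\xi\ge\lambda$ we have
\begin{equation}\label{eq:kernel}
\cD V(x,\lambda)=\lambda M\int\frac{2\,d\nu(y)}{|x-y|\,|x^\lambda-y|\,\big(|x-y|+|x^\lambda-y|\big)}>\frac{\lambda M}{D^3}.
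\end{equation}
\end{lemma}

\begin{proof}
In~$H\coloneqq\{y\cdot\xi<\lambda\}$ we have~$0\le\rho(y)-\rho(y^\lambda)\le\rho(y)$, so~$\nu$ is non-negative and concentrated on~$\Omega$. If a continuous function~$g$ is invariant under the reflection, a change of variables gives
\begin{equation}\label{eq:moments}
\int g\,d\nu=\frac1{\lambda M}\int_{\Omega}g(y)\,(\lambda-y\cdot\xi)\,\rho(y)\,dy .
\end{equation}
Taking~$g\equiv1$ and using~\eqref{eq:barycenter}, we see that~$\nu$ has mass one.

If~$x\cdot\xi>\lambda$, the identity in~\eqref{eq:kernel} follows from
\[
V(x^\lambda)-V(x)=\int_H\big(\rho(y)-\rho(y^\lambda)\big)\left[\frac1{|x^\lambda-y|}-\frac1{|x-y|}\right]dy
\]
and~$|x-y|^2-|x^\lambda-y|^2=4(x\cdot\xi-\lambda)(\lambda-y\cdot\xi)$. If~$x\cdot\xi=\lambda$, it follows from
\[
-\partial_\xi V(x)=\int_{\R^3}\rho(y)\frac{\lambda-y\cdot\xi}{|x-y|^3}\,dy=\int_H\big(\rho(y)-\rho(y^\lambda)\big)\frac{\lambda-y\cdot\xi}{|x-y|^3}\,dy .
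\]
Finally, the inequality holds because~$|x^\lambda-y|\le|x-y|<D$ for~$y\in\Omega\cap H$.
\end{proof}

We can now move the planes. For vertical directions, the symmetry in the next statement is Lichtenstein's theorem.

\begin{proposition}\label{prop:planes}
Assume either that~$\xi=\pm e_3$, or that~$\xi_3=0$ and~\eqref{eq:kepler} holds. Then, the conclusion of Lemma~\ref{lem:inclusion} holds with~$\lambda_0=0$, the density is symmetric with respect to~$\{x\cdot\xi=0\}$, and
\begin{equation}\label{eq:gravity}
-\partial_\xi V(x)>\frac{M}{D^3}\,x\cdot\xi\quad\text{for all }x\in\overline\Omega\text{ with }x\cdot\xi>0.
\end{equation}
\end{proposition}

\begin{proof}
We have~$\cD\psi=\cD V$ in the first case, and~$\cD\psi=\cD V-\omega^2\lambda$ in the second. In both cases,
\begin{equation}\label{eq:absorb}
\cD\psi(x,\lambda)\ge\cD V(x,\lambda)-\frac{\lambda M}{D^3}.
\end{equation}
Suppose that the compact set~$\mathcal C\cap\{\cD\psi\le0\}$ contains a pair with~$\lambda>0$, and let~$(x_\star,\lambda_\star)$ be one with largest~$\lambda$. Lemma~\ref{lem:inclusion} applies with~$\lambda_0=\lambda_\star$, and hence Lemma~\ref{lem:kernel} applies with~$\lambda=\lambda_\star$. Then~\eqref{eq:kernel} and~\eqref{eq:absorb} give~$\cD\psi(x_\star,\lambda_\star)>0$, a contradiction.

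Consequently, Lemma~\ref{lem:inclusion} applies with~$\lambda_0=0$. Using it for both~$\xi$ and~$-\xi$ gives the symmetry, while~\eqref{eq:gravity} is~\eqref{eq:kernel} with~$\lambda=x\cdot\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:symmetry}]
By Proposition~\ref{prop:planes}, the density is symmetric with respect to~$\{x_3=0\}$ and to every plane containing the~$x_3$-axis, and it does not increase as one moves perpendicularly away from any of these planes. Moreover, each~$x\in\Omega$ is joined to~$(x',0)$, and this point to the origin, by a segment in~$\Omega$. Hence~$\Omega$ is connected.
\end{proof}

\section{Proof of the uniqueness result}\label{sec:uniqueness}

From now on,~$\Omega$ is a figure of equilibrium. If~$\omega=0$, Theorem~\ref{th:symmetry} applies to every axis through the origin, and~$\Omega$ is a ball. We therefore assume that~$\omega>0$.

We start with an identity for the derivative of~$\psi$ along a rotation about a horizontal axis. It does not require~\eqref{eq:kepler}, and it will be used again in Section~\ref{sec:momentum}.

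\begin{lemma}\label{lem:rotation}
Let~$\Omega$ be connected. Then,~$\Omega=\{x'\in\Sigma,\ |x_3|<h(x')\}$ for an open set~$\Sigma\subseteq\R^2$ and a positive function~$h\in C^1(\Sigma)$ such that~$h\nabla h$ is bounded and~$h\to0$ at~$\partial\Sigma$. Moreover, setting~$x^\pm\coloneqq(x',\pm h(x'))$,
\[
\eta\coloneqq x_1+h\,\partial_1h,\qquad\text{and}\qquad K(x',y')\coloneqq\frac1{|x^+-y^+|}-\frac1{|x^+-y^-|},
\]
we have, for every~$x'\in\Sigma$,
\begin{equation}\label{eq:rotation}
\int_\Sigma K(x',y')\,dy'=-\partial_3V(x^+),\qquad\int_\Sigma K(x',y')\big(\eta(x')-\eta(y')\big)\,dy'=\omega^2x_1h(x').
\end{equation}
\end{lemma}

\begin{proof}
The representation of~$\Omega$ follows from Proposition~\ref{prop:planes} with~$\xi=e_3$. By~\eqref{eq:gravity},
\begin{equation}\label{eq:vertical}
-\partial_3\psi=-\partial_3V>MD^{-3}x_3\quad\text{in }\overline\Omega\cap\{x_3>0\}.
\end{equation}
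Near a boundary point at which~$\nabla\psi\ne0$, the set~$\{\psi>C_\Omega\}$ is connected, contains the nearby points of~$\Omega$, and does not meet~$\partial\Omega$. Thus it coincides locally with~$\Omega$. By the implicit function theorem,~$h\in C^1(\Sigma)$ and
\begin{equation}\label{eq:implicit}
\nabla_{x'}\psi(x^+)=-\partial_3V(x^+)\,\nabla h(x').
\end{equation}
In view of~\eqref{eq:vertical}, this shows that~$h\nabla h$ is bounded. If~$h$ did not tend to zero at~$\partial\Sigma$, then~$\partial\Omega$ would contain a vertical segment, which is excluded by~\eqref{eq:main} and~\eqref{eq:vertical}.

Fix~$x=x^+$ and let~$N(y)\coloneqq(|x-y|^2+\varepsilon)^{-1/2}$ with~$\varepsilon>0$. The function~$y'\mapsto\int_{-h}^hy_3N\,dy_3$, extended by zero outside~$\Sigma$, is Lipschitz, and so its derivative in~$y_1$ has integral zero. Hence,
\begin{align*}
\int_\Omega\partial_3N\,dy&=\int_\Sigma\big(N(y^+)-N(y^-)\big)\,dy',\\
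\int_\Omega(y_1\partial_3N-y_3\partial_1N)\,dy&=\int_\Sigma\big(N(y^+)-N(y^-)\big)\,\eta(y')\,dy'.
\end{align*}
As~$\nabla N$ is parallel to~$x-y$, the last integrand over~$\Omega$ equals~$x_1\partial_3N-x_3\partial_1N$. Letting~$\varepsilon\to0$, we obtain by dominated convergence the first identity in~\eqref{eq:rotation}, as well as
\[
x_3\partial_1V(x)-x_1\partial_3V(x)=\int_\Sigma K(x',y')\,\eta(y')\,dy'.
\]
By~\eqref{eq:implicit}, the left-hand side is~$-\partial_3V(x)\,\eta(x')-\omega^2x_1h(x')$. This gives the second identity.
\end{proof}

The kernel~$K$ is positive, symmetric, and at most~$|x'-y'|^{-1}$. Multiplying the second identity in~\eqref{eq:rotation} by~$2\eta(x')$ and integrating, we find
\[
0\le\int_\Sigma\int_\Sigma K\,\big(\eta(x')-\eta(y')\big)^2dx'\,dy'=2\omega^2\int_\Sigma\left(x_1^2h-\frac{h^3}3\right)dx'=\omega^2\int_\Omega(x_1^2-x_3^2)\,dx .
\]
The same holds with~$x_2$ in place of~$x_1$. Thus, if~$\Omega$ is connected,
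\begin{equation}\label{eq:inertia}
\int_\Omega x_3^2\,dx\le\int_\Omega x_i^2\,dx\quad\text{for }i=1,2.
\end{equation}

For the rest of this section, we assume~\eqref{eq:kepler}. By Theorem~\ref{th:symmetry}, the set~$\Omega$ is connected,~$\Sigma$ is a disc of radius~$R\le D/2$, and
\[
\Omega=\left\{|x'|<R,\ x_3^2<u(|x'|^2)\right\}
\]
for a continuous function~$u$ on~$[0,R^2]$ with~$u(R^2)=0$. Our goal is to show that~$u$ is affine. Note that
\begin{equation}\label{eq:keplerR}
\omega^2\le\frac{M}{8R^3}.
\end{equation}

By~\eqref{eq:kepler} and~\eqref{eq:gravity}, the gradient of~$\psi$ does not vanish on~$\partial\Omega$. As in the previous proof,~$\Omega$ is then locally a superlevel set of~$\psi$, and so it is of class~$C^{1,\gamma}$. By Subsection~\ref{subsec:potentials}, the functions
\[
\alpha(x)\coloneqq-\int_0^1\partial_1^2V(\tau|x'|,0,x_3)\,d\tau\qquad\text{and}\qquad\beta(x)\coloneqq-\int_0^1\partial_3^2V(x',\tau x_3)\,d\tau
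\]
are continuous on~$\overline\Omega$. By symmetry,~$\nabla V=-(\alpha x',\beta x_3)$ in~$\overline\Omega$, and~\eqref{eq:gravity} gives~$\alpha,\beta\ge MD^{-3}\ge\omega^2$. Therefore,
\[
k\coloneqq\frac{\alpha-\omega^2}{\beta}
\]
is continuous and non-negative on~$\partial\Omega$. From~\eqref{eq:implicit}, we get
\begin{equation}\label{eq:slope}
u'(|x'|^2)=-k(x^+)\qquad\text{and}\qquad\eta(x')=\big(1-k(x^+)\big)\,x_1 .
\end{equation}

\begin{proposition}\label{prop:slope}
We have~$1/2<k\le1$ on~$\partial\Omega$. Moreover,~$\omega^2\le\pi/6$.
\end{proposition}

\begin{proof}
We begin with the upper bound. Let~$\Sigma_+\coloneqq\Sigma\cap\{x_1>0\}$ and suppose that~$m\coloneqq-\inf_{\Sigma_+}\eta>0$. Write~$\tilde y'\coloneqq(-y_1,y_2)$. For fixed heights,~$K$ is a decreasing function of the horizontal distance, so~$0<K(x',\tilde y')\le K(x',y')$ for~$x',y'\in\Sigma_+$. Since~$\eta$ is odd in the first variable, for~$x'\in\Sigma_+$ we have
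\[
\int_\Sigma K(x',y')\,\eta(y')\,dy'=\int_{\Sigma_+}\big(K(x',y')-K(x',\tilde y')\big)\,\eta(y')\,dy'\ge-m\int_\Sigma K(x',y')\,dy'.
\]
Inserting this in~\eqref{eq:rotation}, where~$-\partial_3V=\beta h$, we obtain
\[
\eta(x')+m\ge\frac{\omega^2x_1}{\beta(x^+)}\quad\text{for all }x'\in\Sigma_+.
\]
As~$\beta$ is bounded,~$x_1\to0$ along a minimizing sequence for~$\eta$. But then~$\eta\to0$ by~\eqref{eq:slope}, which contradicts~$m>0$. Hence~$k\le1$. In particular,~$u(s)\le R^2-s$, so that~$\Omega\subseteq B_R$, and~\eqref{eq:keplerR} yields~$\omega^2\le\pi/6$.

For the lower bound, we set
\[
k_0\coloneqq\min_{\partial\Omega}k,\qquad\delta\coloneqq1-k_0,\qquad Q(y)\coloneqq k_0|y'|^2+y_3^2=|y|^2-\delta|y'|^2,
\]
and we suppose that~$\delta\ge1/2$. We first observe that
\begin{equation}\label{eq:cone}
y\in\Omega,\quad|w|\le|y|,\quad Q(w)\le Q(y)\qquad\Longrightarrow\qquad w\in\Omega.
\end{equation}
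Indeed, extend~$u$ by~$R^2-s$ for~$s>R^2$, so that~$\Omega=\{y_3^2<u(|y'|^2)\}$ and~$-1\le u'\le-k_0$ almost everywhere. With~$d\coloneqq|y'|^2-|w'|^2$, we then have
\[
u(|w'|^2)\ge u(|y'|^2)+\min\{d,k_0d\}>y_3^2+\min\{d,k_0d\}\ge w_3^2 .
\]

Now fix~$x=(r,0,z)\in\partial\Omega$ with~$r,z>0$. The vectors
\[
\xi\coloneqq\frac{(z,0,-k_0r)}{\sqrt{z^2+k_0^2r^2}}\qquad\text{and}\qquad n\coloneqq\frac{(k_0r,0,z)}{\sqrt{z^2+k_0^2r^2}}
\]
are tangent and normal, respectively, to the level set of~$Q$ at~$x$. We reflect in the direction~$\xi$ across the plane through~$x$, that is, we take
\[
\lambda\coloneqq x\cdot\xi=\delta r\xi_1>0.
\]
We claim that the assumption of Lemma~\ref{lem:kernel} holds. Let~$y\in\Omega$ with~$y\cdot\xi>\lambda$. If we had~$(y-x)\cdot n>0$, then~$Q(y)>Q(x)$ by convexity. Moreover,~$x$ is a positive combination of~$\xi$ and~$n$, so~$x\cdot(y-x)>0$ and~$|y|>|x|$. By~\eqref{eq:cone}, this would force~$x\in\Omega$. Therefore,~$(y-x)\cdot n\le0$.

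Write~$y=p+\ell\xi$ with~$p\cdot\xi=\lambda$ and~$\ell>0$. Then~$p-x$ is the sum of a non-positive multiple of~$n$ and a multiple of~$e_2$, whence~$p_1\le r$. It follows that
\[
|y|^2-|y^\lambda|^2=4\ell\lambda>0\qquad\text{and}\qquad Q(y)-Q(y^\lambda)=4\ell\,(\lambda-\delta p_1\xi_1)\ge0.
\]
Thus~$y^\lambda\in\Omega$ by~\eqref{eq:cone}, and the claim is proved.

Since~$x^\lambda=x$, the identity in~\eqref{eq:kernel} and Jensen's inequality give
\begin{equation}\label{eq:jensen}
r\xi_1\big(\alpha(x)-k_0\beta(x)\big)=-\partial_\xi V(x)=\lambda M\int\frac{d\nu(y)}{|x-y|^3}\ge\lambda M\left(\int|x-y|^2\,d\nu(y)\right)^{\!-3/2}.
\end{equation}
The last integral can be computed from~\eqref{eq:moments}. Let~$A\coloneqq\fint_\Omega y_1^2\,dy$ and~$B\coloneqq\fint_\Omega y_3^2\,dy$. The odd and the mixed second moments of~$\Omega$ vanish, and so
\[
\int|x-y|^2\,d\nu(y)=|x|^2+2A+B+\frac2\lambda\,(Ar\xi_1+Bz\xi_3)=|x|^2+2A+3B+\frac{2(A-B)}{\delta}.
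\]
We have~$B\le A$ by~\eqref{eq:inertia}, and~$A\le R^2/4$ because the horizontal sections of~$\Omega$ are centered discs of radius at most~$R$. As~$\delta\ge1/2$, the right-hand side is at most~$R^2+6A-B\le5R^2/2$. Hence,~\eqref{eq:jensen} implies
\[
\alpha(x)-k_0\beta(x)\ge\frac12\left(\frac25\right)^{\!3/2}\frac{M}{R^3}.
\]
By symmetry and continuity, this holds on all of~$\partial\Omega$. At a minimum point of~$k$, the left-hand side equals~$\omega^2$. Since~$(5/2)^3<16$, we get~$\omega^2>M/(8R^3)$, in contradiction with~\eqref{eq:keplerR}.
\end{proof}

Next, we select the comparison spheroids by an alternation argument in the spirit of Chebyshev. We call a measure \textit{symmetric} if it is invariant under the rotations about the~$x_3$-axis and under the reflection across~$\{x_3=0\}$.

\begin{lemma}\label{lem:alternation}
Suppose that~$u$ is not affine. Then, after a dilation of~$\Omega$, there are~$\kappa\in(1/2,1)$ and~$t\in(0,1)$ with~$t^2>4/5$ such that
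\[
tE\subseteq\Omega\subseteq E,\qquad\text{where }E\coloneqq\{|x'|^2+x_3^2/\kappa<1\}.
\]
Moreover, there are symmetric probability measures~$\mi$ on~$\partial\Omega\cap\partial(tE)$ and~$\mo$ on~$\partial\Omega\cap\partial E$ such that
\begin{equation}\label{eq:matching}
\int\mathcal Q\,d\mi=t^2\int\mathcal Q\,d\mo\quad\text{for every quadratic form }\mathcal Q.
\end{equation}
\end{lemma}

\begin{proof}
For~$\kappa\in[1/2,1]$, the function~$u_\kappa(s)\coloneqq u(s)+\kappa s$ is positive and non-constant on~$[0,R^2]$. Consider the set of those~$\kappa$ for which all maximum points of~$u_\kappa$ lie to the left of all its minimum points, and the set of those for which they all lie to the right. These two sets are disjoint and, by compactness, relatively open. By Proposition~\ref{prop:slope}, the first contains~$1/2$ and the second contains~$1$. Thus some~$\kappa\in(1/2,1)$ belongs to neither. For this value there are~$s_1<s_2<s_3$ at which~$u_\kappa$ attains alternately its maximum and its minimum, starting with either one.

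After a dilation, we have~$\max u_\kappa=\kappa$ and~$\min u_\kappa=t^2\kappa$ for some~$t\in(0,1)$. Evaluating at~$R^2$ gives~$t\le R\le1$, and the two inclusions follow. Since~$\kappa-1\le u_\kappa'\le\kappa-1/2$, we find
\[
1\ge s_3-s_1\ge\kappa(1-t^2)\left(\frac1{\kappa-1/2}+\frac1{1-\kappa}\right),
\]
that is,~$1-t^2\le3-2\kappa-1/\kappa\le3-2\sqrt2<1/5$.

Let~$\mu_i$ be the symmetric probability measure on~$\{|x'|^2=s_i,\ x_3^2=u(s_i)\}\subseteq\partial\Omega$, and let~$q_i\coloneqq u(s_i)/u_\kappa(s_i)$. The ratio~$u/u_\kappa$ is decreasing, so~$q_2=\vartheta q_1+(1-\vartheta)q_3$ for some~$\vartheta\in[0,1]$. One of the measures~$\mu_2$ and~$\vartheta\mu_1+(1-\vartheta)\mu_3$ is carried by~$\partial E$, and we call it~$\mo$. The other one,~$\mi$, is carried by~$\partial(tE)$. The integrals of~$|x'|^2$ and~$x_3^2$ are~$1-q_2$ and~$\kappa q_2$ for~$\mo$, and~$t^2$ times these values for~$\mi$. By symmetry, this proves~\eqref{eq:matching}.
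\end{proof}

It remains to rule out this configuration. We do so by showing that the potentials of~$\mi$ and~$\mo$ have a large common minorant, as in Doeblin's argument for Markov kernels.

\begin{proof}[Proof of Theorem~\ref{th:main}]
If~$u$ is affine, then~$\Omega$ is a spheroid, which is not prolate as~$k\le1$, and~\eqref{eq:main} and~\eqref{eq:ellipsoid} give~\eqref{eq:maclaurin}. Suppose instead that~$u$ is not affine. With the notation of Lemma~\ref{lem:alternation}, we define~$q\in[0,1]$ and~$\sigma$ by
\[
\int|x'|^2\,d\mo=1-q,\qquad\sigma\coloneqq\int|x|^2\,d\mo=1-q+\kappa q,
\]
and we put~$S\coloneqq E\setminus tE$. Let~$K_{\rm in}$ and~$K_{\rm out}$ be the Newtonian potentials of~$\mi$ and~$\mo$. We claim that, for all~$w\in S$,
\begin{equation}\label{eq:minorant}
\min\{K_{\rm in}(w),K_{\rm out}(w)\}\ge K_\flat(w)\coloneqq\frac1{\sqrt{\sigma+|w|^2}}+\frac{3(1-q)}{16\sqrt2}\,|w'|^2 .
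\end{equation}
Indeed, the binomial series of~$(1-\tau)^{-1/2}$ has positive coefficients, and so
\[
\frac12\left(\frac1{|x-w|}+\frac1{|x+w|}\right)\ge\frac1{(|x|^2+|w|^2)^{1/2}}+\frac32\,\frac{(x\cdot w)^2}{(|x|^2+|w|^2)^{5/2}} .
\]
We integrate in~$x$ with respect to the two measures, which are even. By Jensen's inequality and~\eqref{eq:matching}, the first term contributes at least~$(\sigma+|w|^2)^{-1/2}$ in both cases. In the second term,~$|x|^2+|w|^2$ is at most~$2$ for~$\mo$, and at most~$1+t^2$ for~$\mi$. Furthermore,
\[
\frac1{t^2}\int(x\cdot w)^2\,d\mi=\int(x\cdot w)^2\,d\mo\ge\frac{1-q}2\,|w'|^2 .
\]
Since~$X\mapsto X(1+X)^{-5/2}$ decreases on~$[2/3,1]$, we have~$t^2(1+t^2)^{-5/2}\ge2^{-5/2}$, and~\eqref{eq:minorant} follows.

We now use the equilibrium condition. On~$\overline E$ we can write
\[
\psi=V_E(0)-\mathcal Q-V_{E\setminus\Omega},\qquad\text{where }\mathcal Q\coloneqq V_E(0)-V_E-\frac{\omega^2}2|x'|^2
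\]
is a quadratic form by~\eqref{eq:ellipsoid}. As~$\psi$ is constant on~$\partial\Omega$, it has the same integral with respect to~$\mi$ and~$\mo$. By~\eqref{eq:matching}, this means that
\[
(1-t^2)\int\mathcal Q\,d\mo=\int_{E\setminus\Omega}(K_{\rm in}-K_{\rm out})\,dw\le\int_S(K_{\rm in}-K_\flat)\,dw,
\]
where we used~\eqref{eq:minorant} and~$E\setminus\Omega\subseteq S$ in the last step. Newton's theorem~\eqref{eq:newton} gives~$\int_SK_{\rm in}\,dw=(1-t^2)V_E(0)$. Hence,
\begin{equation}\label{eq:key}
\frac1{1-t^2}\int_SK_\flat\,dw\le\int\left(V_E+\frac{\omega^2}2|x'|^2\right)d\mo .
\end{equation}
We estimate the two sides separately.

By~\eqref{eq:ellipsoid} and~$\omega^2\le\pi/6$, the right-hand side of~\eqref{eq:key} is at most~$\frac{3|E|}{2\sqrt2}\,\mathcal R(\kappa,q)$, where
\begin{gather*}
\mathcal R(\kappa,q)\coloneqq(1-q)\left(g_0(\kappa)+\frac1{12\sqrt{2\kappa}}\right)+q\,g_1(\kappa),\\
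g_0(\kappa)\coloneqq\frac1{\sqrt2}\int_0^\infty\frac{\tau\,d\tau}{(1+\tau)^2(\kappa+\tau)^{1/2}},\qquad g_1(\kappa)\coloneqq\frac1{\sqrt2}\int_0^\infty\frac{\tau\,d\tau}{(1+\tau)(\kappa+\tau)^{3/2}} .
\end{gather*}
The functions~$g_0$ and~$g_1$ are convex, and~$g_0(1)=g_1(1)=2\sqrt2/3$. The substitution~$1+2\tau=v^2$ gives
\[
g_0\big(\tfrac12\big)=2\int_1^\infty\frac{v^2-1}{(v^2+1)^2}\,dv=1,\qquad g_1\big(\tfrac12\big)=2\int_1^\infty\frac{v^2-1}{v^2(v^2+1)}\,dv=\pi-2 .
\]

For the left-hand side, we write~$w=\sqrt X\,(\theta',\sqrt\kappa\,\theta_3)$ with~$X\in[t^2,1)$ and~$\theta\in\Sph^2$. Then~$dw=\frac12\sqrt{\kappa X}\,dX\,d\theta$, and the means of~$|w|^2$ and~$|w'|^2$ over~$\theta$ are~$(2+\kappa)X/3$ and~$2X/3$. By Jensen's inequality in~$\theta$,
\[
\frac1{1-t^2}\int_SK_\flat\,dw\ge\frac{3|E|}2\fint_{t^2}^1\left[\left(\frac\sigma X+\frac{2+\kappa}3\right)^{\!-1/2}+\frac{(1-q)X^{3/2}}{8\sqrt2}\right]dX .
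\]
We apply the tangent line bound~$Y^{-1/2}\ge2^{-1/2}(3/2-Y/4)$ to the first term. Since~$t^2>4/5$, convexity shows that the mean of~$1/X$ over~$[t^2,1]$ is at most~$9/8$, and that of~$X^{3/2}$ is at least~$(9/10)^{3/2}>4/5$. Thus, the left-hand side of~\eqref{eq:key} is at least~$\frac{3|E|}{2\sqrt2}\,\mathcal L(\kappa,q)$, where
\[
\mathcal L(\kappa,q)\coloneqq\frac32-\frac9{32}\,(1-q+\kappa q)-\frac{2+\kappa}{12}+\frac{1-q}{10}.
\]

We have shown that~$\mathcal L\le\mathcal R$ at some point of~$[1/2,1]\times[0,1]$. However,~$\mathcal L-\mathcal R$ is affine in~$q$ and concave in~$\kappa$, so its minimum over this rectangle is attained at a vertex. The values there are
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccc}
(\kappa,q)&(1,0)&(1,1)&(\frac12,0)&(\frac12,1)\\\hline
\mathcal L&\frac{171}{160}>1.06&\frac{31}{32}>0.96&\frac{533}{480}>1.11&\frac{221}{192}>1.15\\
\mathcal R&\frac{17\sqrt2}{24}<1.01&\frac{2\sqrt2}3<0.95&\frac{13}{12}<1.09&\pi-2<1.15
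\end{array}
\]
Hence~$\mathcal L>\mathcal R$ on the whole rectangle. This contradiction shows that~$u$ is affine.
\end{proof}

\section{Uniqueness for small angular momentum}\label{sec:momentum}

We derive Theorem~\ref{th:momentum} from Theorem~\ref{th:main}. A connected figure violating~\eqref{eq:kepler} must cross a wide spherical shell. If~$J$ is small, this shell contains too little mass to keep the pressure positive.

\begin{proof}[Proof of Theorem~\ref{th:momentum}]
After a dilation,~$a=1$ and~$M=4\pi/3$. By Theorem~\ref{th:main}, it is enough to reach a contradiction from~$\omega^2D^3>M$. Let
\[
L^2\coloneqq\fint_\Omega|x|^2\,dx\qquad\text{and}\qquad T\coloneqq16L^{4/3}.
\]
Comparison with the unit ball gives~$L^2\ge3/5$. Therefore~$L^{1/3}>9/10$ and~$T>14L$. By~\eqref{eq:inertia}, we have~$J\ge\frac23\omega ML^2$, and so
\begin{equation}\label{eq:smallomega}
\frac{\omega^2}M\le\frac94\cdot\frac{10^{-5}}{L^4}<\frac1{32^3L^4}=\frac1{8T^3}.
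\end{equation}
Hence~$D>2T$, and~$\Omega$ contains a point with~$|x|>T$. It also contains one with~$|x|\le L<T/2$. Being connected, it meets~$\partial B_r$ for every~$r\in[T/2,T]$.

By Jensen's inequality and~\eqref{eq:barycenter}, we have~$W\ge M^2/(\sqrt2L)$. Thus,~\eqref{eq:virial} yields
\[
\frac{C_\Omega}M\ge\frac5{6\sqrt2\,L}>\frac8T .
\]
Together with~\eqref{eq:main} and~\eqref{eq:smallomega}, this shows that~$V>7M/T$ in~$\Omega\cap\overline{B_T}$.

Set~$\varepsilon\coloneqq T^{-1/2}$. For~$x\in\Omega\cap\partial B_r$ with~$r\in[T/2,T]$, we truncate the kernel at height~$1/\varepsilon$ and use~$\int_{B_\varepsilon}(|z|^{-1}-\varepsilon^{-1})\,dz=M\varepsilon^2/2$ to get
\[
\frac7T<\frac{V(x)}M\le\frac1{2T}+\fint_\Omega\min\left\{\frac1\varepsilon,\frac1{\big|r-|y|\big|}\right\}dy .
\]
We average the outer inequality over~$r\in[T/2,T]$. If~$|y|\le T/4$, the integrand is at most~$4/T$. For any other~$y$, its average is at most
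\[
\frac2T\int_{-T/4}^{T/4}\min\left\{\frac1\varepsilon,\frac1{|\tau|}\right\}d\tau=\frac4T\left(1+\log(16L^2)\right)\le\frac4T\left(1+3L^{2/3}\right),
\]
where we used~$\log16<3$ and~$\log L^2\le3(L^{2/3}-1)$. By Chebyshev's inequality, the points with~$|y|>T/4$ form a fraction at most~$16L^2/T^2=L^{-2/3}/16$ of~$\Omega$. We conclude that
\[
7<\frac12+4+\frac{1+3L^{2/3}}{4L^{2/3}}<6,
\]
which is absurd.
\end{proof}

\section{Optimality of the Kepler condition}\label{sec:sharp}

The existence of widely separated liquid double stars is due to Lichtenstein~\cite{licht}. We include a short construction, together with the asymptotics that we need.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let~$\mathcal X$ be the space of continuous functions on~$\Sph^2$ which are even in~$\theta_2$ and in~$\theta_3$. For~$\varphi\in\mathcal X$ with~$\|\varphi\|_\infty<1/2$, let~$U_\varphi$ be the star-shaped open set whose boundary consists of the points~$x_\varphi(\theta)\coloneqq(1+\varphi(\theta))\theta$. For small~$\varepsilon>0$, we look for a figure~$\Omega=\Omega_1\cup\Omega_2$, where~$\Omega_1\coloneqq U_\varphi+e_1/(2\varepsilon)$ and~$\Omega_2$ is its image under~$y\mapsto\tilde y\coloneqq(-y_1,y_2,y_3)$. We write~$\omega^2=2\varepsilon b$, allowing for the moment any~$b\in\R$. Then,~$\psi$ is constant on~$\partial\Omega$ provided that
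\[
\Phi(\varphi,b,\varepsilon)\coloneqq V_{U_\varphi}(x_\varphi)+\int_{U_\varphi}\frac{\varepsilon\,dy}{|e_1+\varepsilon(x_\varphi-\tilde y)|}+b\left(x_\varphi\cdot e_1+\varepsilon|x_\varphi'|^2\right)-\frac{4\pi}3
\]
vanishes on~$\Sph^2$.

The map~$\Phi$ takes values in~$\mathcal X$, vanishes at~$(0,0,0)$, and is of class~$C^1$ near this point. Indeed, the only singular term is the first one, whose derivative in the direction~$\zeta$ is
\[
\theta\longmapsto\int_{\Sph^2}\frac{(1+\varphi(\hat\theta))^2\,\zeta(\hat\theta)}{|x_\varphi(\theta)-x_\varphi(\hat\theta)|}\,d\hat\theta+\theta\cdot\nabla V_{U_\varphi}(x_\varphi(\theta))\,\zeta(\theta).
\]
This operator depends continuously on~$\varphi$ in norm, since~$|x_\varphi(\theta)-x_\varphi(\hat\theta)|\ge|\theta-\hat\theta|/2$. At~$\varphi=0$, it is a compact perturbation of~$-\frac{4\pi}3\mathrm{Id}$, and it multiplies the spherical harmonics of degree~$l$ by~$\frac{4\pi}{2l+1}-\frac{4\pi}3$. It is therefore an automorphism of the subspace~$\mathcal X_0\subseteq\mathcal X$ of functions orthogonal to~$\theta_1$. Since~$\partial_b\Phi(0,0,0)=\theta_1$, the implicit function theorem provides solutions~$(\varphi,b)\in\mathcal X_0\times\R$ which tend to zero with~$\varepsilon$.

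For small~$\varepsilon>0$, the function~$\psi$ is strictly superharmonic in~$\Omega$, so both conditions in~\eqref{eq:main} hold. As in Section~\ref{sec:prelim}, we have~$\int_{\Omega_1}\partial_1\psi\,dx=0$, that is
\[
\omega^2\int_{\Omega_1}x_1\,dx=\int_{\Omega_1}\int_{\Omega_2}\frac{x_1-y_1}{|x-y|^3}\,dy\,dx .
\]
It follows that~$\omega^2=(1+o(1))M\varepsilon^3$ as~$\varepsilon\to0^+$, and in particular that~$\omega^2>0$. Since~$D=(1+o(1))/\varepsilon$, we conclude that~$\omega^2D^3/M\to1$.
\end{proof}

\end{document}
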